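# Isomorphism Testing for Small Eigenvalue Multiplicity and Small Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grohe, Neuen and Schweitzer (FOCS 2018) showed that the exponent in the running time of an isomorphism test can be made polylogarithmic in the maximum degree. We prove the same for two linear-algebraic parameters. Isomorphism of $n$-vertex graphs of eigenvalue multiplicity $k$, and congruence of $n$-point sets in dimension $k$, can be decided in time $n^{\mathcal O((\log k)^c)}$, where $c$ is an absolute constant. The best earlier parameterized bound known to us, due to Arvind and Rattan (2014), is $k^{\mathcal O(k)}n^{\mathcal O(1)}$ for both problems.

## 1 Introduction

Around 1980, polynomial time isomorphism tests were found for graphs of bounded genus, of bounded degree [25], and of bounded eigenvalue multiplicity [6]. In each case the exponent grew at least linearly with the parameter. Following Babai's quasipolynomial time algorithm [4], Grohe, Neuen and Schweitzer [14] made the exponent polylogarithmic in the degree. Their work led to $n^{\operatorname{polylog}(k)}$-tests for genus [28], tree width [34] and excluded minors [15], and to the question of which parameters $k$ admit such a test (see [13]).

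For eigenvalue multiplicity, the third classical parameter, this question has to our knowledge remained open. Evdokimov and Ponomarenko [11] improved the $n^{\mathcal O(k)}$ bound of [6] to a fixed-parameter algorithm, and Arvind and Rattan [2] reached $k^{\mathcal O(k)}n^{\mathcal O(1)}$. We show that the answer is positive.

**Theorem 1.1.** *Isomorphism of $n$-vertex graphs whose adjacency eigenvalues, with at most one exception, have multiplicity at most $k$ can be decided deterministically in time $n^{\mathcal O((\log k)^c)}$, for an absolute constant $c$.*

For general graphs, a recent preprint of Hajiaghayi and JafariRaviz [17] gives the bound $n^{\mathcal O(\log n)}$. Already for $k=(\log n)^2$, neither this bound nor that of [2] has exponent $o(\log n)$, whereas our exponent is $(\log\log n)^{\mathcal O(1)}$. The earlier algorithms remain faster for very small and very large $k$.

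The difficulty lies in a single eigenspace, where one has to find the symmetries of a finite point set. This is a classical problem of computational geometry. It can be solved in time $n^{\mathcal O(d)}$ in dimension $d$ [1, 7], and in time $d^{\mathcal O(d)}$ times a polynomial for rational inputs [3].

**Theorem 1.2.** *Congruence of two $n$-point sets in $\mathbb Q^d$ can be decided deterministically in time $n^{\mathcal O((\log d)^c)}$ plus a polynomial in the input length, for an absolute constant $c$.*

Our group-theoretic tool is the central idea of [14]: one changes the action of a group until it has an *almost $D$-ary sequence* of invariant partitions. The non-abelian composition factors of a finite linear group of dimension $d$ embed into $S_D$ with $D$ quasipolynomial in $d$. Its cyclic factors, however, are unbounded, so these groups lie outside the class $\widehat\Gamma_D$ treated in [14, 17, 28]. We extend the change of action so that the semi-regular levels of the sequence absorb the cyclic factors.

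This allows us to search inside a given linear group, but the input provides no such group. We build one recursively from the symmetries of small neighborhoods. Closest pairs are a familiar source of neighborhoods in congruence testing [7], but their degree is usually bounded by the kissing number, which is exponential in $d$. Our main technical contribution is a bound that is already effective for quasipolynomially many points.

**Theorem 1.3.** *There is an absolute constant $c_1\ge1$ such that the following holds with $\gamma(d)=1/(c_1(\log d)^3)$. Among $n$ points in $\mathbb R^d$ with pairwise distances at least $1$, at most $4n^{2-\gamma(d)}$ ordered pairs have distance exactly $1$.*

The saving in the exponent has to depend on $d$. Indeed, for every $\varepsilon>0$, Karthik and Manurangsi [19] construct sets with $n^{2-\varepsilon}$ closest pairs in dimension $(\log n)^{\mathcal O_\varepsilon(1)}$.

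**Outline.** Theorem 1.3 is proved in Section 3. Section 4 extends the change of action and derives the subroutines we need. Section 5 contains the main algorithm (Theorem 5.4), from which Theorems 1.1 and 1.2 are deduced in Section 6.

## 2 Preliminaries

We write $\log$ for the binary logarithm and assume $d,k\ge2$ and $D\ge6$.

### 2.1 Configurations

A *configuration* $\mathfrak X=(V,\chi)$ is a finite set $V$ together with a coloring $\chi$ of $V^2$. We write $\operatorname{Iso}(\mathfrak X,\mathfrak X')$ for the set of color-preserving bijections and $\mathfrak X[U]$ for the configuration induced on $U\subseteq V$. For an equivalence relation $F$, the *quotient* $\mathfrak X/F$ colors a pair $(B,C)$ of classes with the set $\chi(B\times C)$.

**Definition 2.1.** A configuration is *$d$-dimensional* if there is an injective map $p\colon V\to\mathbb R^d$ such that $\|p(v)-p(w)\|$ depends only on $\chi(v,w)$.

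This property passes to induced configurations and to refinements of the coloring. Our algorithm never needs to know $p$. An automorphism permutes $p(V)$ isometrically and fixes its centroid, so the automorphism group is isomorphic to a finite subgroup of $\mathrm{GL}_d(\mathbb R)$.

Let $\mathcal A$ be the space of real $V\times V$ matrices whose entries depend only on the color. It is closed under the entrywise product $\circ$. The configuration is *coherent* if $\mathcal A$ contains the identity and is closed under transposition and matrix multiplication. The Weisfeiler–Leman algorithm [33] refines two configurations to coherent ones in polynomial time without changing the isomorphisms between them.

Let $\mathfrak X$ be coherent. Its *fibers* are the classes of vertices $v$ with equal $\chi(v,v)$, and it is *homogeneous* if there is only one fiber. A *parabolic* is an equivalence relation that is a union of color classes. The equivalence relation generated by a set of colors is a parabolic, because it is the support of a matrix in $\mathcal A$.

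In the homogeneous case all matrices in $\mathcal A$ have constant row sums. So the classes of a parabolic have equal size, and the size of $N_a(v)=\{w\mid\chi(v,w)=a\}$ does not depend on $v$. This size is the *valency* of the color $a$. A color and its transpose have the same valency.

### 2.2 Group theory

Groups are given by generators and cosets by generators and a representative. We use the standard polynomial time algorithms for permutation groups [32], including the computation of the socle [18]. For a subgroup with a polynomial time membership test, generators and the action on its cosets can be computed in time polynomial in the degree and the index. If a union of given cosets is itself a coset, it can be computed in polynomial time.

The class $\widehat\Gamma_D$ consists of the finite groups whose composition factors embed into $S_D$. It contains $S_D$ and is closed under subgroups and quotients [25]. In particular, every simple section (quotient of a subgroup) of $S_D$ embeds into $S_D$.

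Let $G\le\operatorname{Sym}(\Omega)$. An *invariant sequence* is a sequence $\mathfrak B_0,\dots,\mathfrak B_h$ of $G$-invariant partitions, each refining the previous one, that leads from $\{\Omega\}$ to the partition into singletons. The *children* of a block $B\in\mathfrak B_{i-1}$ are the blocks of $\mathfrak B_i$ inside $B$. The *local group* at $B$ is the group induced on its children by the setwise stabilizer $G_B$. The sequence is *almost $D$-ary* if every block has at most $D$ children or a semi-regular local group.

A *string* is a map $\mathfrak x\colon\Omega\to\Sigma$, and $\mathfrak x^g$ is defined by $\mathfrak x^g(\alpha^g)=\mathfrak x(\alpha)$. We write $A_m^{(t)}$ for the action of $A_m$ on $t$-element sets. We use two results of Grohe, Neuen and Schweitzer.

**Theorem 2.2** ([14, Theorem 7.3]). *Given a permutation group $G$ of degree $n$, an almost $D$-ary sequence and strings $\mathfrak x,\mathfrak y$, one can compute $\{g\in G\mid\mathfrak x^g=\mathfrak y\}$ in time $n^{\operatorname{polylog}(D)}$.*

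**Theorem 2.3** ([14, Theorem 3.13 and Lemma 4.4]). *Let $G\in\widehat\Gamma_D$ be primitive of degree $n$. Then $|G|=n^{\mathcal O(\log D)}$, or $\operatorname{Soc}(G)$ has index at most $n^{1+\log D}$ and has an invariant sequence whose local groups are permutationally equivalent to $A_m^{(t)}$, with $m\le D$ and $t\le m/2$. The case that applies, the sequence and the equivalences can be computed in polynomial time.*

These results, and several quoted in Section 4.1, depend on the classification of finite simple groups.

## 3 The number of closest pairs

### 3.1 The high-level idea

Call a point set *separated* if its pairwise distances are at least $1$. A large separated set does not fit into a ball of squared radius very close to $1/2$. We use this to cut the set into *cells*, which cannot be put into a noticeably smaller ball without losing almost all of their points.

Suppose two cells span many unit distances. After centering and scaling, inner products are at most $1$ within each cell and almost $1$ for many pairs across. We show that this forces many points of one cell into a cap. A cap fits into a smaller ball, which is a contradiction.

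### 3.2 Finding a cap

Let $L\ge17$ and let $r\ge14$ be an even integer. A finite set of vectors is *$L$-normal* if all squared norms are at most $L$ and any two distinct members have inner product at most $1$. Let
$$\Delta(x,y)=\max\{0,\,1-\langle x,y\rangle\}.$$
For a positive integer $m$, a pair $(\mu,\nu)$ of probability distributions is *$(m,\varepsilon)$-aligned* if independent $x\sim\mu$ and $y\sim\nu$ satisfy
$$\mathbb E\,e^{-r\Delta(x,y)/m}\ge e^{-r\varepsilon/m}.$$
For small $m$, a small fraction of pairs with $\Delta\approx0$ is enough for this. For large $m$ it says that $\Delta$ is small on average. The next lemma squares $m$ and roughly doubles $\varepsilon$. The last step of its proof is a sifting argument in the style of Kelley, Lovett and Meka [20].

**Lemma 3.1.** *Let $\mu$ and $\nu$ each be a distribution on an $L$-normal set, with all point probabilities at most $(3m^22^rL^{r+1})^{-1}$. Suppose $(\mu,\nu)$ is $(m,\varepsilon)$-aligned, where $1/r\le\varepsilon\le1/8$, and let $\varepsilon'=2\varepsilon+8\varepsilon^2+6/r$. Then there is an $(m^2,\varepsilon')$-aligned pair $(\mu',\nu')$ with $\mu',\nu'\le m^2e^{2r\varepsilon'}\nu$ pointwise.*

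*Proof.* Let $x,x'\sim\mu$ and $y_1,\dots,y_m,y_1',\dots,y_m'\sim\nu$ be independent. Let $\bar y$ and $\bar y'$ be the averages of the $y_i$ and of the $y'_j$. Put
$$Z=\langle\bar y,\bar y'\rangle,\qquad \Delta_1=\frac1m\sum_i\Delta(x,y_i),\qquad \Delta_2=\frac1{m^2}\sum_{i,j}\Delta(y_i,y'_j).$$

*Claim 1.* $\mathbb E\langle x,\bar y\rangle^r\ge\frac12e^{-r(\varepsilon+4\varepsilon^2)}$.

*Proof.* By Jensen's inequality,
$$\mathbb E\,e^{-r\Delta_1}=\mathbb E_x\big(\mathbb E_y\,e^{-r\Delta(x,y)/m}\big)^m\ge e^{-r\varepsilon}.$$
The event $\Delta_1>2\varepsilon$ contributes at most $e^{-2r\varepsilon}\le\frac12e^{-r\varepsilon}$ to this expectation. Outside this event we have $\langle x,\bar y\rangle\ge1-\Delta_1\ge e^{-\Delta_1-4\varepsilon^2}$, because $1-z\ge e^{-z-z^2}$ on $[0,\frac12]$. The claim follows since $r$ is even. ⌟

*Claim 2.* $\mathbb E Z^r\le3\,\mathbb E\,e^{-r\Delta_2}+2^{1-r}$ and $\mathbb E\langle x,x'\rangle^r\le4$.

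*Proof.* We have $\mathbb EZ^{r+1}=\|\mathbb E\,\bar y^{\otimes(r+1)}\|^2\ge0$, and hence $\mathbb EZ^r\le\mathbb E[Z^r(1+2Z)]$. Since $|Z|\le L$, the event that $y_i=y'_j$ for some $i,j$ contributes at most $2^{-r}$ to the right-hand side. Outside this event $Z=1-\Delta_2\le1$. Then $Z^r(1+2Z)$ is at most $2^{-r}$ if $Z<0$, and at most $3e^{-r\Delta_2}$ if $Z\ge0$. This proves the first inequality. The same argument with $\mu$ and $1$ in place of $\nu$ and $m$ proves the second. ⌟

The Cauchy–Schwarz inequality for the tensors $\mathbb E\,x^{\otimes r}$ and $\mathbb E\,\bar y^{\otimes r}$ gives
$$\big(\mathbb E\langle x,\bar y\rangle^r\big)^2\le\mathbb E\langle x,x'\rangle^r\cdot\mathbb EZ^r .$$
So $\mathbb EZ^r\ge q/16$, where $q=e^{-r(2\varepsilon+8\varepsilon^2)}$. As $q\ge e^{-3r/8}\ge64\cdot2^{-r}$, Claim 2 yields
$$\mathbb E\,e^{-r\Delta_2}\ge q/96\ge e^{1-r\varepsilon'}.$$

Let $f=e^{-r\Delta/m^2}$ and $\theta=e^{-r\varepsilon'/m^2}$. Then $e^{-r\Delta_2}$ is the product of the $m^2$ factors $f(y_i,y'_j)\in(0,1]$. Order these factors, and let $P_l$ be the expectation of the product of the first $l$. Since $P_0=1$ and $P_{m^2}\ge e\,\theta^{m^2}$, some $l$ satisfies $P_l\ge e^{1/m^2}\theta P_{l-1}$. For this $l$,
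$$P_l-\theta P_{l-1}\ge\theta P_{l-1}/m^2\ge e^{-2r\varepsilon'}/m^2 .$$

Let $f(y_i,y_j')$ be the $l$-th factor. No earlier factor involves both $y_i$ and $y'_j$. So once all other variables are fixed, the product of the earlier factors has the form $a(y_i)b(y'_j)$, where $a$ and $b$ take values in $(0,1]$. By averaging, we can fix the other variables such that
$$\mathbb E\big[a(y_i)\,b(y'_j)\,(f(y_i,y'_j)-\theta)\big]\ge e^{-2r\varepsilon'}/m^2 .$$
In particular $\mathbb Ea$ and $\mathbb Eb$ are at least $e^{-2r\varepsilon'}/m^2$. The distributions $\mu'=a\nu/\mathbb Ea$ and $\nu'=b\nu/\mathbb Eb$ are as required. ∎

**Lemma 3.2.** *Suppose $\eta\ge1/r$ and $\eta\log(2rL)\le1/300$. Let $S$ and $T$ be $L$-normal sets of size at least $L^{3r}$ such that $\langle x,y\rangle\ge1-3\eta$ for at least an $e^{-\eta r}$ fraction of the pairs in $S\times T$. Then there is a unit vector $u$ such that $\langle u,y\rangle\ge1/2$ for at least $e^{-2r}|T|$ vectors $y\in T$.*

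*Proof.* The assumptions imply $2rL\le2^{r/300}$. Let $m_i=2^{2^i}$ and let $\ell$ be minimal with $m_\ell\ge2rL$. Then $\ell\ge1$, $m_\ell\le(2rL)^2$ and $2^\ell\le2\log(2rL)$.

Define $\varepsilon_0=5\eta$ and $\varepsilon_{i+1}=2\varepsilon_i+8\varepsilon_i^2+6/r$. The numbers $z_i=1+8(\varepsilon_i+6/r)$ satisfy $z_0\le1+88\eta$ and $z_{i+1}\le z_i^2$. So $z_\ell\le e^{176/300}<2$, and $\varepsilon_i\le1/8$ for all $i\le\ell$.

The uniform distributions on $S$ and $T$ are $(m_0,\varepsilon_0)$-aligned. We apply Lemma 3.1 $\ell$ times. As $\varepsilon_{i+1}\ge2\varepsilon_i$, the distributions obtained exceed the uniform distribution on $T$ by a factor of at most
$$\prod_{i<\ell}m_i^2e^{2r\varepsilon_{i+1}}\le m_\ell^2\,e^{4r\varepsilon_\ell}\le(2rL)^4e^{r/2}\le e^r .$$
Thus all point probabilities stay at most $e^rL^{-3r}$. This suffices for each application, because $3m_i^2L\le(2rL)^3\le2^r$ for $i<\ell$.

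We end with an $(m_\ell,1/8)$-aligned pair of distributions on $T$. For $\beta=r/m_\ell$ we have $0\le\beta\Delta\le1$, so
$$1-\beta/8\le\mathbb E\,e^{-\beta\Delta}\le1-\beta\,\mathbb E\Delta/2 .$$
Hence $\mathbb E\Delta\le1/4$, and the two means have inner product at least $3/4$. One of them has length at least $3/4$. Let $u$ be its direction. If the conclusion failed for $u$, this length would be at most $1/2+\sqrt L\,e^{-r}<3/4$. ∎

### 3.3 Decomposition into cells

The following estimate is a variant of Rankin's bound [31]. All balls are closed.

**Lemma 3.3.** *A ball in $\mathbb R^d$ of squared radius $\frac12+\frac1{32d}$ contains at most $65d$ points of a separated set.*

*Proof.* Let the center be $0$ and let $g=1/(32d)$. At most one point has norm less than $1/2$. Let $K$ be the Gram matrix of the other $N$ points. For $i\ne j$ we have $-1\le K_{ij}\le g$, and thus $K_{ij}^2\le g-(1-g)K_{ij}$. On the diagonal this inequality fails by at most $2$. Since $\sum_{i,j}K_{ij}\ge0$ and $K$ has rank at most $d$,
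$$\frac{N^2}{16d}\le\frac{(\operatorname{tr}K)^2}{d}\le\sum_{i,j}K_{ij}^2\le gN^2+2N .$$
So $N\le64d$. ∎

*Proof of Theorem 1.3.* Let $X\subseteq\mathbb R^d$ be a separated set of $n$ points with $\delta n^2>0$ ordered pairs at distance $1$. We call these pairs *contacts*. Put $\rho=\ln(4/\delta)>1$. It suffices to show that $\ln n=\mathcal O(\rho(\log d)^3)$.

Comparing volumes gives $\delta n\le3^d$, so $\ln n\le3\rho$ if $\rho\ge d$. Assume $\rho<d$. Let $L=17d$ and $\eta=1/(c_0\log d)$, let $r$ be the least even integer with $r\ge\rho/\eta$, and let $J=\lceil\ln(16d)/\eta\rceil$. Since $r\le3c_0d\log d$, the numerical assumptions of Lemma 3.2 hold for a sufficiently large absolute constant $c_0$. Moreover $\rho+2rJ+3r\ln L=\mathcal O(\rho(\log d)^3)$. It therefore suffices to derive a contradiction from
$$e^{-\rho-2rJ}\,n\ge L^{3r}.\tag{3.1}$$

A *cell* is a set $S\subseteq X$ of at least $L^{3r}$ points, together with a center $o_S\in\mathbb R^d$ and a number $g_S>1/(32d)$, such that

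1. $\|x-o_S\|^2\le\frac12+g_S$ for all $x\in S$, and
2. every ball of squared radius $\frac12+(1-\eta)g_S$ contains fewer than $e^{-2r}|S|$ points of $S$.

*Claim 1.* There are cells $S,T$, possibly equal, such that at least a $\delta/2$ fraction of $S\times T$ consists of contacts.

*Proof.* We first show that every set of at least $\delta n/4$ points of $X$ in a unit ball contains a cell. Start with this set and $g=1/2$. While Condition 2 fails, intersect the set with a violating ball and replace $g$ by $(1-\eta)g$. By (3.1), at least $L^{3r}>65d$ points remain during the first $J$ steps. So $g>1/(32d)$ by Lemma 3.3. Since $(1-\eta)^J/2\le1/(32d)$, the process stops with a cell before step $J$.

Now remove cells from $X$ as long as possible. Every unit ball then contains fewer than $\delta n/4$ remaining points. So fewer than $\delta n^2/2$ contacts involve a remaining point, and the claim follows by averaging. ⌟

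*Claim 2.* For a cell $S$ and a unit vector $u$, fewer than $e^{-2r}|S|$ points $x\in S$ satisfy $\langle u,x-o_S\rangle\ge\sqrt{\eta g_S}$.

*Proof.* Such points satisfy $\|x-o_S-\sqrt{\eta g_S}\,u\|^2\le\frac12+(1-\eta)g_S$. ⌟

Let $S,T$ be as in Claim 1 and let $w=o_S-o_T$. For $(x,y)\in S\times T$ write $a=x-o_S$ and $b=y-o_T$. By Condition 2 and Claim 2, all but a $4e^{-2r}\le\delta/4$ fraction of these pairs satisfy
$$\|a\|^2\ge\tfrac12+(1-\eta)g_S,\qquad \langle w,a\rangle\ge-\|w\|\sqrt{\eta g_S},$$
$$\|b\|^2\ge\tfrac12+(1-\eta)g_T,\qquad \langle w,b\rangle\le\|w\|\sqrt{\eta g_T}.$$
If such a pair is a contact, then $\|a-b+w\|=1$, and therefore
$$\begin{aligned}2\langle a,b\rangle&\ge(1-\eta)(g_S+g_T)+\|w\|^2-2\|w\|\sqrt\eta\,(\sqrt{g_S}+\sqrt{g_T})\\&\ge(1-3\eta)(g_S+g_T)\;\ge\;2(1-3\eta)\sqrt{g_Sg_T}.\end{aligned}$$
This holds for at least a $\delta/4\ge e^{-\eta r}$ fraction of $S\times T$.

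For distinct $x,x'\in S$, separation and Condition 1 give $\langle x-o_S,x'-o_S\rangle\le g_S$. Also $(\frac12+g_S)/g_S\le17d$. So $(S-o_S)/\sqrt{g_S}$ is $L$-normal, and likewise $(T-o_T)/\sqrt{g_T}$. Lemma 3.2 applies to these two sets. As $\sqrt\eta\le1/2$, its conclusion contradicts Claim 2 for $T$. ∎

## 4 Groups with restricted non-abelian composition factors

**Definition 4.1.** Let $\mathcal G_D$ be the class of finite groups whose *non-abelian* composition factors embed into $S_D$.

This class is closed under quotients and extensions. It is also closed under subgroups, because simple sections of $S_D$ embed into $S_D$.

### 4.1 Linear groups and primitive groups

**Lemma 4.2.** *There is an increasing function $D(d)=d^{\mathcal O(\log d)}$ such that every finite subgroup of $\mathrm{GL}_d(\mathbb C)$ is in $\mathcal G_{D(d)}$.*

*Proof.* Let $T$ be a non-abelian simple section of such a group. By the theorem of Feit and Tits [12] (see also [21]), $T$ has a faithful projective complex representation of degree at most $d$, or it is a section of $\mathrm{Sp}_{2m}(2)$ with $2^m\le d$. In the second case $T$ embeds into $S_{d^2}$.

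In the first case we use the known minimal degrees (see [22, Section 5.3]). For $T=A_m$ they give $m=\mathcal O(d)$. For $T$ of Lie type and rank $\ell$ over $\mathbb F_q$ they give $d\ge q^{\Omega(\ell)}$ [23]. Hence $|T|=q^{\mathcal O(\ell^2)}=d^{\mathcal O(\log d)}$, and the regular representation suffices. Sporadic groups affect only the constants. ∎

**Lemma 4.3.** *Let $G\in\mathcal G_D$ be primitive of degree $n$. Then $|G:\operatorname{Soc}(G)|=n^{\mathcal O((\log D)^2)}$.*

*Proof.* First suppose $\operatorname{Soc}(G)=T^\ell$ with $T$ non-abelian simple. By the O'Nan–Scott Theorem [10], $\ell\le\log n$ and $G/\operatorname{Soc}(G)\le\operatorname{Out}(T)\wr K$, where $K\le S_\ell$ is the group induced by $G$ on the factors. As $K$ has no alternating composition factor of degree greater than $D$, we have $|K|\le D^{\ell-1}$ [5, Lemma 2.2]. Moreover $|\operatorname{Out}(T)|=\mathcal O(\log|T|)=\mathcal O(D^2)$ (see [14, Lemma 3.5]). So the index is $n^{\mathcal O(\log D)}$.

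Otherwise $n=p^\ell$ for a prime $p$, and $H=G/\operatorname{Soc}(G)$ embeds into $\mathrm{GL}_\ell(p)$. In any primitive group of degree $n$, the product of the orders of the abelian composition factors is at most $n^4$ (Pyber [30], see also [16]). It remains to bound the non-abelian factors of $H$.

For a group $T$, let $w(T)$ be the largest divisor of $|T|$ composed of primes in $\{2,3,5\}\setminus\{p\}$. A solvable completely reducible subgroup of $\mathrm{GL}_\ell(p)$ has order at most $n^3$ [29, 35]. This applies to the Sylow $q$-subgroups of $H$ for $q\ne p$, so $w(H)\le n^9$. Since $w$ is multiplicative along a composition series, it suffices to show
$$\log|T|=\mathcal O((\log D)^2)\cdot\log w(T)$$
for every non-abelian simple $T\le S_D$.

For $T=A_m$ we have $\log|T|\le m\log D$ and $\log w(T)=\Omega(m)$. Every other $T$ has order $D^{\mathcal O(\log D)}$, by the bound of Cameron and Maróti [9, 26] applied to a faithful action of minimum degree. Also $w(T)\ge2$, since $|T|$ is even and divisible by $3$ or $5$. ∎

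### 4.2 Changing the action

We now extend [14, Theorem 4.6] to $\mathcal G_D$. It is convenient to phrase the construction in terms of subgroup chains.

**Theorem 4.4.** *Let $G\le\operatorname{Sym}(\Omega)$ be in $\mathcal G_D$ and let $n=|\Omega|$. In time $n^{\mathcal O((\log D)^2)}$ one can compute an action of $G$ on a set $\Omega^*$, an almost $D$-ary sequence for this action, and a $G$-equivariant surjection $\Omega^*\to\Omega$.*

*Proof.* A chain $K_0\ge\dots\ge K_\ell$ is *admissible* if each $K_i$ is normal in $K_{i-1}$ or has index at most $D$ in it. The preimage of an admissible chain under a homomorphism into $K_0$ is admissible, and its indices are no larger. A transitive group of degree $n$ *has cost $e$* if an admissible chain leads from it to a subgroup of index at most $n^e$ that fixes a point. By conjugation, this point can be prescribed.

*Claim 1.* If $G$ is transitive and all local groups of some invariant sequence have cost $e$, then $G$ has cost $e$.

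*Proof.* Let $\Omega=B_0\supseteq\dots\supseteq B_h=\{\alpha\}$ be the blocks containing a point $\alpha$. Let $P_i$ be the local group at $B_{i-1}$ and $b_i$ its degree. Suppose we have reached a subgroup $K\le G_{B_{i-1}}$. Pull the chain for $P_i$ and the point $B_i$ back along $K\to P_i$. This leads to a subgroup of $G_{B_i}$ of index at most $b_i^e$ in $K$. The total index is at most $\prod_ib_i^e=n^e$. ⌟

*Claim 2.* Transitive $\widehat\Gamma_D$-groups have cost $\mathcal O(\log D)$.

*Proof.* In $A_m^{(t)}$ with $m\le D$ and $t\le m/2$, fix the elements of a $t$-set one at a time. This chain is admissible and has index at most $m^t\le\binom mt^{\log D}$.

For a primitive group, apply Theorem 2.3. If the group is small, pass to the trivial subgroup in one normal step. Otherwise pass to the socle, which is transitive, and use Claim 1. Finally, every transitive group has an invariant sequence with primitive local groups, so Claim 1 applies again. ⌟

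*Claim 3.* Transitive $\mathcal G_D$-groups have cost $\mathcal O((\log D)^2)$.

*Proof.* By Claim 1 we may assume that the group is primitive. Pass to the socle, whose index is bounded by Lemma 4.3. An abelian socle is regular, and we pass on to the trivial group. A non-abelian socle is a transitive $\widehat\Gamma_D$-group, and Claim 2 applies. ⌟

These proofs are constructive. Every subgroup involved has a polynomial time membership test and index $n^{\mathcal O((\log D)^2)}$, so the chains can be computed within the time bound.

For transitive $G$, take the chain $G=K_0\ge\dots\ge K_\ell$ from Claim 3, with $K_\ell\le G_\alpha$. Let $\Omega^*$ be the set of right cosets of $K_\ell$, mapped onto $\Omega$ by $K_\ell g\mapsto\alpha^g$. The right cosets of the groups $K_i$ define an invariant sequence. Its local groups are equivalent to the actions of $K_{i-1}$ on the cosets of $K_i$, which are regular or have degree at most $D$.

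For intransitive $G$, do this for each orbit and take the disjoint union, padding the sequences to equal length. The local group at the new root is trivial and hence semi-regular. ∎

### 4.3 Operations on cosets

A *$D$-coset* from $\Omega$ to $\Omega'$ is the empty set or a set $Gg$, where $G\le\operatorname{Sym}(\Omega)$ is in $\mathcal G_D$ and $g\colon\Omega\to\Omega'$ is a bijection. Direct products and induced actions of $D$-cosets are again $D$-cosets.

**Corollary 4.5.** *Given a $D$-coset on $n$ points and colorings of the points and pairs on both sides, the $D$-coset of its color-preserving members can be computed in time $n^{\operatorname{polylog}(D)}$.*

*Proof.* Shift the coset to a group and view the colorings as strings on $\Omega^2$. Pull them back along the surjection given by Theorem 4.4 and apply Theorem 2.2. ∎

We refer to this operation as *selecting* members of a coset.

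**Lemma 4.6.** *Let $I,I'$ be disjoint sets, and let $\Omega_i$, $i\in I\cup I'$, be disjoint nonempty sets of total size $n$. Suppose we are given a $D$-coset $\Lambda$ from $I$ to $I'$ and, for all $i,j\in I\cup I'$, a $D$-coset $\Phi_{ij}$ from $\Omega_i$ to $\Omega_j$. Assume that the family $(\Phi_{ij})$ contains the identity maps and is closed under inversion and composition.*

*Then the bijections $f\colon\bigcup_{i\in I}\Omega_i\to\bigcup_{j\in I'}\Omega_j$ for which some $g\in\Lambda$ satisfies $f|_{\Omega_i}\in\Phi_{i,i^g}$ for all $i\in I$ form a $D$-coset. It can be computed in time $n^{\operatorname{polylog}(D)}$.*

*Proof.* The relation $\Phi_{ij}\neq\emptyset$ is an equivalence relation. Color the indices by their classes and select the color-preserving members of $\Lambda$. If there are none, the answer is empty. Otherwise they form a coset $Hg$. Lift $g$ and the generators of $H$ using arbitrary members of the $\Phi_{ij}$, and add generators of $\prod_{i\in I}\Phi_{ii}$. The resulting group has this product as a normal subgroup with quotient $H$, so it is in $\mathcal G_D$. ∎

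We also need to map sets of strings onto each other. For $\widehat\Gamma_D$-groups the next lemma is a theorem of Neuen [28]. Our proof for $\mathcal G_D$ combines Theorem 4.4 with ideas from the hypergraph algorithms of Miller [27] and Wiebking [34].

**Lemma 4.7.** *Given a $D$-coset $\Lambda$ on $n$ points and nonempty sets $Y,Y'$ of at most $m$ strings, one can compute $\{g\in\Lambda\mid Y^g=Y'\}$ in time $(n+m)^{\operatorname{polylog}(D)}$.*

*Proof.* After shifting and applying Theorem 4.4, we may assume that $\Lambda$ is a group $G\le\operatorname{Sym}(\Omega)$ with an almost $D$-ary sequence. Blocks on different levels are regarded as distinct.

A *view* is a pair $\omega=(Z,\bar B)$ of a set $Z\in\{Y,Y'\}$ and a tuple $\bar B$ of blocks. Let $R(\omega)$ be the set of restrictions of the strings in $Z$ to the union of these blocks. For a second view $\omega'=(Z',\bar B')$ let
$$G(\omega,\omega')=\{g\in G\mid \bar B^g=\bar B',\ R(\omega)^g=R(\omega')\}.$$
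Let $\Phi(\omega,\omega')$ be the $D$-coset from $R(\omega)$ to $R(\omega')$ that this set induces. These cosets contain the identity maps and are closed under inversion and composition. We use two operations.

(a) *From a $D$-coset $M\supseteq\Phi(\omega,\omega')$ we can compute $G(\omega,\omega')$.* From $\{g\in G\mid\bar B^g=\bar B'\}\times M$, select the pairs $(g,h)$ with $h(z)(\alpha^g)=z(\alpha)$ for all $z\in R(\omega)$ and all $\alpha$ in the domain of $z$. Then project onto the first component.

(b) *Views of tuples reduce to views of single blocks.* For empty tuples $G(\omega,\omega')=G$. Otherwise, splitting off the last block gives views $\omega_1,\omega_2$ with $R(\omega)\subseteq R(\omega_1)\times R(\omega_2)$. From $\Phi(\omega_1,\omega_1')\times\Phi(\omega_2,\omega_2')$ select the members that map $R(\omega)$ onto $R(\omega')$, and apply (a).

We now compute $G(\omega,\omega')$ for all $\omega=(Z,B)$ and $\omega'=(Z',B')$ with single blocks $B,B'$ on the same level, from the bottom up. The answer is obtained at the root. The set is empty unless $G$ maps $B$ to $B'$, so assume that it does. For singleton blocks we only have to compare the sets of letters that occur.

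Suppose the local group at $B$ is semi-regular. Let $\bar B$ list all children of $B$. The elements of $G$ that map $B$ to $B'$ produce at most $|B|$ images of $\bar B$. Apply (b) to each image and take the union.

Otherwise $B$ has at most $D$ children. Let $I$ be the set of tuples of at most $\log m$ children of $B$, and let $\Theta$ be the disjoint union of the sets $R(Z,\bar B)$ for $\bar B\in I$. Then $|\Theta|\le2m^{1+\log D}$. Define $I'$ and $\Theta'$ from $\omega'$ in the same way.

We say that $z\in\Theta$ *names* $y\in R(\omega)$ if $y$ extends $z$ and, for each child $C$ of $B$, more than half of the extensions of $z$ in $R(\omega)$ agree with $y$ on $C$. Each $z$ names at most one string. Conversely, every $y$ has a name. To find one, start with the empty tuple. As long as the restriction of $y$ does not name $y$, append a child that violates the condition. Each step at least halves the number of extensions, so there are at most $\log m$ steps.

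The bijections between the children of $B$ and of $B'$ induce a $D$-coset from $I$ to $I'$. Apply Lemma 4.6 to it and to the cosets $\Phi$ obtained by (b). This gives a $D$-coset from $\Theta$ to $\Theta'$. Select the members that preserve the relation "$z_1$ and $z_2$ name the same string". They induce a $D$-coset from $R(\omega)$ to $R(\omega')$. Every element of $G(\omega,\omega')$ respects naming, so this coset contains $\Phi(\omega,\omega')$, and (a) applies.

The number of operations and the sizes of their domains are polynomial in $n^{(\log D)^2}$ and $m^{\log D}$. ∎

## 5 Isomorphism of low-dimensional configurations

In this section $D=D(d^2)$. By Lemma 4.2, the isomorphisms between two $d$-dimensional or $d^2$-dimensional configurations form a $D$-coset. We begin with the step that combines the results of recursive calls.

**Lemma 5.1.** *Let $\mathfrak X,\mathfrak X'$ be $d$-dimensional configurations on at most $n$ vertices, covered by families $(U_i)_{i\in I}$ and $(U_j)_{j\in I'}$ of at most $n^2$ nonempty sets each. Suppose we are given the isomorphisms between any two of the configurations induced on these sets, and a $D$-coset $\Lambda$ from $I$ to $I'$. Then the $D$-coset*
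$$\{f\in\operatorname{Iso}(\mathfrak X,\mathfrak X')\mid\exists g\in\Lambda\ \forall i\in I\colon U_i^f=U_{i^g}\}$$
*can be computed in time $n^{\operatorname{polylog}(d)}$.*

*Proof.* Apply Lemma 4.6 with $\Omega_i=\{i\}\times U_i$. Color each pair $((i,v),(j,w))$ by the color of $(v,w)$ and by whether $v=w$, and select the color-preserving members. On the second coordinates they induce exactly the required isomorphisms. ∎

The geometry enters through the next two lemmas. In both, $\mathfrak X$ is a homogeneous coherent $d$-dimensional configuration on $n$ vertices, and $p$ is a map as in Definition 2.1.

**Lemma 5.2.** *If $F$ is a parabolic with $s\ge2$ classes, then some color outside $F$ has valency at most $4ns^{-\gamma(d)}$.*

*Proof.* Among the colors outside $F$, let $a$ have the smallest distance, and let $n_a$ be its valency. Scale this distance to $1$. Choose one vertex from each class, uniformly and independently. The chosen points form a separated set, and the expected number of pairs of color $a$ among them is $nn_a(s/n)^2$. By Theorem 1.3 this is at most $4s^{2-\gamma(d)}$. ∎

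A set $B\subseteq V$ is *resolving* if the strings $(\chi(u,v))_{u\in B}$, for $v\in V$, are pairwise distinct.

**Lemma 5.3.** *Let $F$ be maximal among the parabolics other than $V^2$. Then every class of $F$ is resolving, or $\mathfrak X/F$ is $d^2$-dimensional.*

*Proof.* Translate the centroid of $p(V)$ to $0$. The Gram matrix is then $K=-\frac12HEH$, where $E$ is the matrix of squared distances and $H$ is the projection orthogonal to the all-ones vector. So $K\in\mathcal A$. Let $A_F$ be the adjacency matrix of $F$ and let $Q$ be the pseudoinverse of $K\circ A_F$. The pseudoinverse of a symmetric matrix is a polynomial in it, so $Q\in\mathcal A$.

For a class $B$, let $P_B$ be the matrix with columns $p(v)$, $v\in B$. Then $\Pi_B=P_BQ_{BB}P_B^{\mathsf T}$ is the orthogonal projection onto the span of $p(B)$, and
$$\operatorname{tr}(\Pi_B\Pi_C)=\sum_{v\in B,\,w\in C}(QKQ)_{vw}K_{vw}.$$
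This is the value of the matrix $A_F\big((QKQ)\circ K\big)A_F\in\mathcal A$ on $B\times C$. The diagonal of that matrix is constant. So the distance between $\Pi_B$ and $\Pi_C$ in $\mathbb R^{d\times d}$ is determined by the color of any pair in $B\times C$.

In particular, equality of the projections defines a parabolic containing $F$. If it equals $F$, then the map $B\mapsto\Pi_B$ shows that $\mathfrak X/F$ is $d^2$-dimensional. Otherwise it equals $V^2$, and the span of each class contains all of $p(V)$. Then a vertex is determined by its inner products with the members of any class, so every class is resolving. ∎

**Theorem 5.4.** *Given $d$ and two $d$-dimensional configurations $\mathfrak X,\mathfrak X'$ on $n$ vertices, one can compute $\operatorname{Iso}(\mathfrak X,\mathfrak X')$ in time $n^{\mathcal O((\log d)^c)}$, for an absolute constant $c$.*

*Proof.* Choose $c\ge3$ such that Corollary 4.5 and Lemmas 4.7 and 5.1 take time $n^{\mathcal O((\log d)^c)}$ on inputs of size polynomial in $n$. We also require this bound for Babai's algorithm [4] whenever $\log n=\mathcal O((\log d)^3)$. The hidden constant in the last condition does not affect $c$. Let $\sigma=2^{-c-2}\gamma(d)$.

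If $n^\sigma<4$, we use Babai's algorithm. Otherwise we refine both inputs to coherent configurations and distinguish three cases. All constructions are carried out on both inputs. If the inputs differ in the frequency of a color or in the case that applies, we return $\emptyset$. We do the same for calls on inputs of different sizes. Before each recursive call, the colors of its two inputs are jointly renumbered.

**Case 1: there are several fibers.** For each loop color, make one recursive call to compute the isomorphisms between the two fibers of this color. Select the color-preserving members of the direct product of the results.

From now on $\mathfrak X$ is homogeneous. A color is *sparse* if its valency is at most $n^{1-\sigma}$. The set $C$ of sparse colors contains the loop color and is closed under transposition.

**Case 2: the sparse colors generate $V^2$.** Recursively compute the isomorphisms between any two configurations induced on sets $N_a(u)$, where $a\in C$ and $u\in V\cup V'$. We then proceed layer by layer, as in [25].

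Fix $v\in V$ and consider each $v'\in V'$. Let $W_0=\{v\}$, and let $W_{i+1}$ be the union of the sets $N_a(u)$ for $(u,a)\in W_i\times C$. Define $W'_i$ from $v'$ in the same way. Let $\Lambda_0$ consist of the map $v\mapsto v'$. Let $\Lambda_{i+1}$ be the set of isomorphisms from $\mathfrak X[W_{i+1}]$ to $\mathfrak X'[W'_{i+1}]$ that extend a member of $\Lambda_i$.

Lemma 5.1 computes $\Lambda_{i+1}$ from the cover by the sets $N_a(u)$, with $\Lambda_i$ acting on the index set $W_i\times C$. Here the loop color ensures that the resulting maps extend members of $\Lambda_i$. Since $W_n=V$, the set $\Lambda_n$ consists of all isomorphisms that map $v$ to $v'$. Return the union over all $v'$.

**Case 3: the sparse colors generate a smaller parabolic.** Go through the colors in order, and add each one whose addition keeps the generated parabolic different from $V^2$. The result is an isomorphism-invariant maximal parabolic $F\ne V^2$. Let $s$ be its number of classes. No color outside $F$ is sparse, so Lemma 5.2 gives $s^{\gamma(d)}\le4n^\sigma\le n^{2\sigma}$. Hence
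$$s^{2^c}\le\sqrt n.\tag{5.1}$$
Recursively compute the isomorphisms between any two classes of the two inputs.

Suppose first that every class is resolving. Fix a class $B$ of $\mathfrak X$ and consider each class $B'$ of $\mathfrak X'$. Identify the vertices with their strings on $B$ and $B'$, respectively. Apply Lemma 4.7 to $\operatorname{Iso}(\mathfrak X[B],\mathfrak X'[B'])$ and these two sets of strings. The result induces a $D$-coset from $V$ to $V'$ that contains all isomorphisms mapping $B$ to $B'$. Select its color-preserving members, and return the union over all $B'$.

Otherwise both quotients are $d^2$-dimensional by Lemma 5.3. Compute their isomorphisms by one recursive call with parameter $d^2$, and apply Lemma 5.1 to the covers by classes.

In every case the output is exactly $\operatorname{Iso}(\mathfrak X,\mathfrak X')$, and all recursive calls have fewer vertices.

**Running time.** Let $\kappa=\kappa(d)=A(\log d)^c$. We choose the absolute constant $A$ so large that $\sigma\kappa\ge7$ and that, for $n\ge2$, the work outside recursive calls is at most $n^{\kappa/2}$. A call on one vertex counts as one step. We show by induction on $n$, for all $d$ simultaneously, that the total cost is at most $n^\kappa$.

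In Case 1, with fibers of sizes $n_i$, the recursive calls cost at most
$$\sum_in_i^\kappa\le n(n-1)^{\kappa-1}\le n^\kappa-n^{\kappa-1}.$$
In Case 2 they cost at most $4n^4\cdot n^{(1-\sigma)\kappa}\le n^\kappa/2$. In Case 3 we use $\kappa(d^2)=2^c\kappa$ and (5.1) to bound their cost by
$$4s^2(n/s)^\kappa+s^{2^c\kappa}\le n^\kappa/4+n^{\kappa/2}\le n^\kappa/2 .$$
In each case, adding $n^{\kappa/2}$ keeps the total at most $n^\kappa$. ∎

## 6 Applications

### 6.1 Congruence of point sets

*Proof of Theorem 1.2.* Color each pair of points by its squared distance. The two configurations are $d$-dimensional, and they are isomorphic exactly if the sets are congruent. Apply Theorem 5.4. ∎

The algorithm only has to know which distances are equal. It therefore also applies to real coordinates whenever distances can be compared exactly.

**Corollary 6.1.** *Affine equivalence of two $n$-point sets in $\mathbb Q^d$ can be decided within the time bound of Theorem 1.2.*

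*Proof.* We use a standard normalization (see [8]). Center each set $X$, restrict to its span, and let $Q=\sum_{x\in X}xx^{\mathsf T}$. Two sets are affinely equivalent exactly if their normalized sets $Q^{-1/2}X$ are congruent. The normalized squared distances $(x-y)^{\mathsf T}Q^{-1}(x-y)$ are rational and can be computed in polynomial time. ∎

### 6.2 Isomorphism for graphs of small eigenvalue multiplicity

As in [2, 6], we project the vertices to the eigenspaces. The symmetry groups of the projections are too large to be listed, so we combine them using Corollary 4.5.

*Proof of Theorem 1.1.* We may assume that the adjacency matrices $A$ and $A'$ have the same characteristic polynomial. Let $\lambda_1,\dots,\lambda_s$ be the distinct eigenvalues, where only $\lambda_s$ may have multiplicity greater than $k$. Let $f$ be the minimal polynomial and $f_i=f/(x-\lambda_i)$. The projection onto the $i$-th eigenspace of $A$ is $\Pi_i=f_i(A)/f_i(\lambda_i)$. After factoring $f$ over $\mathbb Q$ [24], we compute it exactly over $\mathbb Q(\lambda_i)$ in polynomial time. Primed objects are defined from $A'$ in the same way.

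For $i<s$, let $\mathfrak X_i$ be the configuration on the set $X_i=\{\Pi_ie_v\mid v\in V\}$ in which a pair $(x,y)$ has the color $(\langle x,x\rangle,\langle x,y\rangle,\langle y,y\rangle)$. It is $k$-dimensional. Theorem 5.4 computes the $D(k)$-coset $\operatorname{Iso}(\mathfrak X_i,\mathfrak X'_i)$.

For $0\le j<s$ let $Y_j=\{(\Pi_1e_v,\dots,\Pi_je_v)\mid v\in V\}$. Let $\Lambda_j$ be the set of bijections $Y_j\to Y'_j$ that preserve inner products in every coordinate. The set $\Lambda_0$ consists of a single map. For $j\ge1$ we have $Y_j\subseteq Y_{j-1}\times X_j$. A member of $\Lambda_j$ preserves equality in each coordinate, so it is the restriction of a member of $\Lambda_{j-1}\times\operatorname{Iso}(\mathfrak X_j,\mathfrak X'_j)$. We obtain $\Lambda_j$ by selecting the members of this product that map $Y_j$ onto $Y'_j$. By induction every $\Lambda_j$ is a $D(k)$-coset, and each step works on at most $n^2$ points.

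Finally, $A=\lambda_sI+\sum_{i<s}(\lambda_i-\lambda_s)\Pi_i$. So a bijection $V\to V'$ is an isomorphism exactly if it maps $\Pi_i$ to $\Pi'_i$ for all $i<s$, that is, if it induces a member of $\Lambda_{s-1}$. Color each element of $Y_{s-1}$ and $Y'_{s-1}$ by the number of vertices it represents. The graphs are isomorphic exactly if $\Lambda_{s-1}$ has a color-preserving member, which Corollary 4.5 decides. ∎

The proof works for all symmetric rational matrices, with an additional cost polynomial in their bit length. It thus covers Laplacian spectra and weighted graphs. Taking $\lambda_s=0$ gives the same bound for graphs whose adjacency matrix has real rank at most $k$.

## 7 Concluding Remarks

Eigenvalue multiplicity and dimension admit isomorphism tests with a polylogarithmic exponent, as degree and genus do. The change of action from [14] makes it possible to search in finite linear groups within this time, and Theorem 1.3 makes it possible to find these groups recursively. We have not tried to optimize the constant $c$.

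Several questions remain. We do not know whether Theorem 1.3 holds with $\gamma(d)=\Omega(1/\log d)$, or whether canonical forms can be computed within our time bounds. It would also be interesting to reach the running time $2^{\operatorname{polylog}(k)}n^{\mathcal O(1)}$ for eigenvalue multiplicity $k$, which would subsume both Theorem 1.1 and the bound of [2].
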